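\documentclass[12pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[letterpaper,textwidth=5.90in,textheight=8.40in,centering]{geometry}
\usepackage{amsmath,amssymb,mathtools}
\usepackage{microtype}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\M}{\mathcal M}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\WP}{\mathrm{WP}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\rad}{\operatorname{rad}}
\newcommand{\Ext}{\operatorname{Ext}}
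\newcommand{\modu}{\operatorname{mod}}
\newcommand{\Area}{\operatorname{Area}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\genus}{\operatorname{genus}}
\newcommand{\load}{\operatorname{load}}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\left\|#1\right\|}

\title[Sharp diameter of moduli space]{The sharp Teichm\"uller diameter of the thick part of moduli space for large genus}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{32G15, 30F60, 57K20, 05C10}
\keywords{Teichm\"uller metric, moduli space, diameter, large genus, joint crossing number}

\begin{document}

\begin{abstract}
We show that the $\eps$-thick part of $\M_g$ has Teichm\"uller diameter
$\log(g/\eps)+o(\log g)$ and radius $\frac12\log(g/\eps)+o(\log g)$,
uniformly in $\eps$, and we exhibit an asymptotic center. The proof
rests on a way of splitting a surface along an arbitrary system of arcs
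which nearly preserves the sum of the squares of the boundary lengths.
The same construction proves Negami's joint crossing conjecture for
orientable surfaces up to a factor $g^{o(1)}$, in place of the
previously known factor $g$.
\end{abstract}
\maketitle

\section{Introduction}

Let $\M_g$ be the moduli space of closed hyperbolic surfaces of genus
$g$. For $X,Y\in\M_g$, let $K(X,Y)$ be the least dilatation of an
orientation-preserving quasiconformal homeomorphism $X\to Y$. The
Teichm\"uller distance is
\[
 d_T(X,Y)=\tfrac12\log K(X,Y).
\]
It is unbounded on $\M_g$, but the set $\M_g^{\geq\eps}$ of surfaces
with systole at least $\eps$ is compact. We write
$\diam_T(\M_g^{\geq\eps})$ for its diameter with respect to $d_T$, and
\[
 \rad_T(\M_g^{\geq\eps})
 =\min_{Z\in\M_g^{\geq\eps}}\ \max_{X\in\M_g^{\geq\eps}}d_T(Z,X)
\]
for its radius. For $g\geq3$ put
\[
 \vartheta(g)=\sqrt{\log g\cdot\log\log g}.
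\]
We determine the leading term of both quantities.

\begin{theorem}\label{thm:main}
There are universal constants $C$ and $g_0$ such that, for all
$g\geq g_0$ and all $0<\eps\leq1$,
\begin{align*}
 \log\frac g\eps-C&\leq\diam_T(\M_g^{\geq\eps})
   \leq\log\frac g\eps+C\vartheta(g),\\
 \frac12\log\frac g\eps-C&\leq\rad_T(\M_g^{\geq\eps})
   \leq\frac12\log\frac g\eps+C\vartheta(g).
\end{align*}
\end{theorem}

\begin{remark}
Thus any two $\eps$-thick surfaces of genus $g$ are related by a map of
dilatation at most $\eps^{-2}g^{2+o(1)}$, and neither exponent can be
lowered. A single explicit surface $Z_g$, modeled on a balanced binary
tree, gives the upper bound for the radius for every $\eps$.
\end{remark}

For the Weil--Petersson metric, normalized by
$\norm\mu_{\WP}^2=\int|\mu|^2dA$, we obtain an explicit counterpart to
the recent lower bound of Wu \cite{Wu}.

\begin{corollary}\label{cor:wp}
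We have
\[
 \frac1{454\sqrt6}
 \leq\liminf_{g\to\infty}\frac{\diam_{\WP}(\M_g)}{\sqrt g\log g}
 \leq\limsup_{g\to\infty}\frac{\diam_{\WP}(\M_g)}{\sqrt g\log g}
 \leq2\sqrt\pi .
\]
\end{corollary}

The first inequality is the theorem of \cite{Wu}. We do not prove that
the Weil--Petersson limit exists.

Theorem~\ref{thm:main} has a purely topological companion. Negami
\cite{Ne} proved that two graphs with $e_1$ and $e_2$ edges, embedded in
a closed orientable surface of genus $g$, can be superimposed by a
homeomorphism with $O(g\,e_1e_2)$ crossings. He conjectured that
$O(e_1e_2)$ crossings suffice. We prove this up to a subpolynomial
factor; the conjecture with a universal constant is not settled here.

\begin{theorem}\label{thm:negami}
There is a universal constant $C$ with the following property. Let $G_1$
and $G_2$ be finite graphs with $e_1$ and $e_2$ edges, embedded in a
closed oriented surface of genus $g\geq3$. Then there is an
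orientation-preserving homeomorphism $h$ of the surface such that $G_1$
and $h(G_2)$ meet only in transverse crossings of edges, and the number
of crossings is at most
\[
 e^{C\vartheta(g)}\,e_1e_2 .
\]
\end{theorem}

Earlier work on the size of $\M_g$ in large genus concerns orders of
magnitude. Cavendish--Parlier \cite{CP} placed the Weil--Petersson
diameter between multiples of $\sqrt g$ and $\sqrt g\log g$, and Wu
\cite{Wu} showed by a volume comparison that the second order is the
correct one. For the Teichm\"uller metric, Rafi--Tao \cite{RT} proved
that $\diam_T(\M_g^{\geq\eps})$ is comparable to $\log(g/\eps)$. Their
upper bound uses $O(\log g)$ rounds of simultaneous moves. Each round
multiplies the dilatation by a constant, so the exponent of $g$ is left
undetermined. Their lower bound compares a surface having a short
dividing curve with one modeled on an expander, and our lower bound
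sharpens that example. For Negami's problem see also
\cite{AB,RS,MSTW,FHM}. We know of no earlier bound in which the factor
in front of $e_1e_2$ is sublinear in $g$.

\subsection*{Strategy of the proof of Theorem~\ref{thm:main}}
Let $S$ be a compact oriented surface of genus $g$ with one boundary
component. Call a pants decomposition of $S$ \emph{balanced} if its dual
graph is the rooted binary tree obtained by repeatedly bisecting a row
of $g$ leaves, with a loop attached at each leaf. This is a single
topological type. The main estimate says that it can be placed
efficiently with respect to any system of arcs.

\begin{theorem}\label{thm:balanced}
Let $g\geq3$, and let $\cA$ be a system of $N$ disjoint arcs which cut
$S$ into discs. Then $S$ has a balanced pants decomposition $\cP$ such
that, for all real numbers $(x_a)_{a\in\cA}$,
\begin{equation}\label{eq:balanced}
 \sum_{\alpha\in\cP}\Bigl(\sum_{a\in\cA}i(a,\alpha)\,x_a\Bigr)^2
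 \leq e^{C\vartheta(g)}\,N\sum_{a\in\cA}x_a^2 .
\end{equation}
Here $i$ is the geometric intersection number and $C$ is universal.
\end{theorem}

A thick surface $X$ has a cell decomposition of bounded geometry with
$O(g)$ cells. Let $Z_g$ be the closed surface built from a balanced
decomposition with curves of length one. Through Kerckhoff's formula,
the squared operator norm in \eqref{eq:balanced} bounds the dilatation,
and we get $K(X,Z_g)\leq g^{1+o(1)}$. Shortening the long collars of an
$\eps$-thick surface costs a further factor $O(1/\eps)$. This bounds the
radius, and hence the diameter. The matching lower bound comes from
about $g/3$ disjoint dividing curves, considered all at once.

\subsection*{Strategy of the proof of Theorem~\ref{thm:balanced}}
Cut $\partial S$ into about $k$ intervals and pair them at random. About
one arc in $k$ has both ends in the same pair. We would like to split
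off the subsurfaces spanned by these arcs and to repeat this about $k$
times on what remains. That would give about $k^2$ subsurfaces, each met
by about $N/k$ arcs. The sum of the squares of the boundary lengths
would stay near $N^2$, and we could recurse with little loss.

The difficulty is that the selected arcs may be nearly parallel and span
almost no genus. We split off whatever genus they span. The unused
selected arcs are then pairwise unlinked, and we hold them in
\emph{reserve}. Since the reserve is planar, the next subdivision of the
boundary can be chosen so that all of it is selected again. Hence an arc
which has been selected once is never lost, and the number of arcs not
yet selected decays geometrically. On the other hand, the reserve is
isotropic for the intersection form, so it contains at most half of a
basis. It follows that nearly all of the genus is split off after
$O(k\log k)$ rounds, whatever the arcs are.

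\subsection*{Plan of the paper}
Section~\ref{sec:prelim} collects notation and standard facts. The
splitting is constructed in Section~\ref{sec:split} and iterated in
Section~\ref{sec:trees}. In Section~\ref{sec:balance} we rebalance the
resulting tree and obtain Theorem~\ref{thm:balanced}.
Section~\ref{sec:negami} proves Theorem~\ref{thm:negami}, and
Section~\ref{sec:center} estimates the distance to $Z_g$.
Theorem~\ref{thm:main} and Corollary~\ref{cor:wp} are proved in
Section~\ref{sec:diameter}.

\section{Notation and geometric background}\label{sec:prelim}

All surfaces are oriented. We use $C$ and $c$ for positive universal
constants whose values may vary between occurrences. The norm of a
matrix is its $\ell^2$ operator norm.

\subsection{Extremal length}
Let $\alpha$ be an essential simple closed curve on a closed Riemann
surface $X$. Its extremal length $\Ext_X(\alpha)$ is the reciprocal of
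the largest modulus of an annulus with core $\alpha$. By the theorem of
Jenkins and Strebel \cite{St}, there is a holomorphic quadratic
differential $q$ with $\int_X|q|=1$ whose regular horizontal
trajectories fill a cylinder with core $\alpha$. The cylinder has height
$\Ext_X(\alpha)^{-1/2}$ and circumference $\Ext_X(\alpha)^{1/2}$, and
every closed curve homotopic to $\alpha$ has $|q|^{1/2}$-length at least
this circumference. We call $q$ the \emph{differential of $\alpha$}.

Kerckhoff \cite{Ke} proved that the least dilatation in the homotopy
class of an orientation-preserving homeomorphism $f:X\to Y$ equals
\begin{equation}\label{eq:kerckhoff}
 \sup_\alpha\frac{\Ext_Y(f(\alpha))}{\Ext_X(\alpha)} .
\end{equation}
If $X$ has hyperbolic metric $\rho|dz|^2$ and systole at least $1/10$,
the mean value inequality gives, for every holomorphic $q$,
\begin{equation}\label{eq:mean}
 \frac{|q|}{\rho}(z)\leq C\int_{B(z,1/20)}|q| .
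\end{equation}

\subsection{Collars}
The cyclic cover associated with a simple closed geodesic of length
$\ell$ is
\begin{equation}\label{eq:cylinder}
 \{x+iy:0<y<\pi\}/(x\sim x+\ell),\qquad
 ds^2=\frac{dx^2+dy^2}{\sin^2y}.
\end{equation}
The standard collar $\{\sin y>\tanh(\ell/2)\}$ embeds in the surface,
and disjoint geodesics have disjoint standard collars
\cite[Chapter~4]{Bu}. For $\ell\leq1$ the modulus of the standard collar
lies between $2/\ell$ and $\pi/\ell$, and its width exceeds $1$. In
particular, if all curves of a pants decomposition have length
$\ell\leq1$, then the systole is $\ell$.

\subsection{Graphs and arc systems}
Let $G$ be a finite graph in the interior of a surface. Its \emph{faces}
are the boundary components of a regular neighborhood, and its
\emph{genus} is the total genus of that neighborhood. Deleting an edge
lowers the genus by at most one. Suppose that $G$ is connected.
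\begin{enumerate}
\item[(G1)] If $G$ has more than one face, then every face shares an
edge with a different face. Deleting that edge merges the two faces,
preserves the genus, and leaves $G$ connected.
\item[(G2)] If $G$ has one face and positive genus, then it has a
nonseparating edge. Deleting that edge lowers the genus by one and
produces two faces.
\end{enumerate}

An \emph{arc system} on a compact connected surface with nonempty
boundary is a finite set $\cA$ of disjoint properly embedded arcs.
Parallel and inessential arcs are allowed. The system \emph{fills} if it
cuts the surface into discs. In that case the surface is a regular
neighborhood of the dual graph, which has a vertex in each disc and an
edge across each arc.

If the surface has genus $g$ and one boundary component, a \emph{basis}
is a system of $2g$ arcs which cuts it into a single disc. Every filling
system contains a basis: discard the arcs dual to a spanning tree.

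\begin{lemma}\label{lem:fill}
Let $\cA$ fill $S$. Let $Y\subset S$ be a connected subsurface, each of
whose boundary components is transverse to $\cA$ and not null-homotopic
in $S$. Then the components of $\cA\cap Y$ fill $Y$.
\end{lemma}

\begin{proof}
No component of $\partial Y$ lies in a disc of $S\setminus\cA$. So
$\partial Y$ meets each such disc in arcs, which cut it into discs.
\end{proof}

\subsection{Tree decompositions and their load}
A \emph{tree decomposition} of a surface is a pants decomposition in
which every nonseparating curve has the same pair of pants on both
sides. Suppose that $S$ has genus $g$ and one boundary component. The
dual graph is then a rooted binary tree with a loop at each of its $g$
leaves. The leaves correspond to one-holed tori, which we call
\emph{handles}. The \emph{depth} is the largest number of vertices on a
path from the root to a leaf.

From now on we count $\partial S$ as a curve of every pants
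decomposition $\cP$ of $S$, and we set $i(a,\partial S)=2$ for each arc
$a$. Homotopies of arcs may move the endpoints along the boundary.
Define
\begin{equation}\label{eq:load}
 \load(\cP)=\max_{a\in\cA}\sum_{\alpha\in\cP}i(a,\alpha)\,|\alpha|,
 \qquad |\alpha|=\sum_{a\in\cA}i(a,\alpha).
\end{equation}
Let $M$ be the matrix with entries $M_{\alpha a}=i(a,\alpha)$. By
Cauchy--Schwarz,
$(Mx)_\alpha^2\leq|\alpha|\sum_aM_{\alpha a}x_a^2$. Summing over
$\alpha$ gives
\begin{equation}\label{eq:schur}
 \norm M^2\leq\load(\cP).
\end{equation}

\section{Splitting a surface along an arc system}\label{sec:split}

\subsection{The linking matrix}
Let $F$ be a surface of genus $h\geq1$ with one boundary component, and
let $\cB$ be a basis. Two arcs are \emph{linked} if their endpoints
alternate along $\partial F$. For $\cD\subset\cB$, let $\Omega_\cD$ be
the alternating matrix over $\mathbb F_2$ whose entry is $1$ exactly for
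linked pairs. The relation between its rank and the genus is classical
\cite{CL,Mo}.

\begin{lemma}\label{lem:rank}
\leavevmode
\begin{enumerate}
\item A set of pairwise unlinked arcs of $\cB$ has at most $h$ elements.
\item Every $\cD\subset\cB$ has a subset $\cC$ with the following
properties. The complement $F'$ of an open regular neighborhood of
$\partial F\cup\cC$ is connected, has one boundary component, and has
genus $h-|\cC|/2$. The arcs of $\cB\setminus\cC$ form a basis of $F'$,
and the arcs of $\cD\setminus\cC$ are pairwise unlinked on
$\partial F'$.
\end{enumerate}
\end{lemma}

\begin{proof}
Cap off $\partial F$ by a disc, and let $U_\cD$ be the union of this
disc with a regular neighborhood of $\partial F\cup\cD$. This is a disc
with bands, and $\Omega_\cD$ is its intersection form modulo $2$. Hence
$U_\cD$ has genus $\frac12\rank\Omega_\cD$ and has
$1+|\cD|-\rank\Omega_\cD$ boundary components. In particular
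$\Omega_\cB$ is nonsingular. Pairwise unlinked arcs span an isotropic
subspace, which proves (1).

An alternating matrix has a nonsingular principal submatrix whose size
is its rank. Choose $\cC\subset\cD$ indexing such a submatrix of
$\Omega_\cD$; it may be empty. Then $U_\cC$ has one boundary component
and genus $|\cC|/2$. Since $\cC\subset\cB$, the complement $F'$ is
connected, and $\cB\setminus\cC$ cuts it into a disc. Finally, $U_\cD$
is obtained from $U_\cC$ by attaching bands along $\partial F'$, and the
two surfaces have the same genus. So no two of these bands are linked.
\end{proof}

\subsection{Subdivisions adapted to unlinked arcs}
Cut points on $\partial F$ are always taken distinct from the endpoints
of arcs.

\begin{lemma}\label{lem:clusters}
Suppose that $\partial F$ is cut into at most $2k$ intervals, and let
$\cR$ be a set of pairwise unlinked arcs. Then the subdivision has a
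refinement into at most $18k$ intervals, and these can be sorted into
\emph{clusters} of one or two intervals, so that each arc of $\cR$ has
both ends in the same cluster.
\end{lemma}

\begin{proof}
Draw $\cR$ as disjoint chords of a disc. Join two distinct intervals
$I,J$ by an edge if some chord runs between them. The resulting simple
graph is outerplanar, so it has at most $4k$ edges. For each edge, let
$I_J$ be the smallest subinterval of $I$ containing the ends of all
chords from $I$ to $J$, and define $J_I\subset J$ in the same way.

A chord which starts between two chords from $I$ to $J$ must end in
$I\cup J$. Therefore $I_J$ and $I_{J'}$ are disjoint when $J\neq J'$.
Add a cut point immediately outside each end of each $I_J$. There are at
most $16k$ new cut points. Let the two intervals containing $I_J$ and
$J_I$ form a cluster, and let every other interval be a cluster by
itself.

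A chord between distinct original intervals now has its ends in one
cluster. Consider a chord with both ends in $I$. The subinterval of $I$
which it spans contains no end of a chord leaving $I$. Every new cut
point is adjacent to such an end, so this subinterval contains no new
cut point. Thus both ends lie in one interval of the refinement.
\end{proof}

\subsection{One round}
For the rest of this section, $S$ has genus $g$ and one boundary
component, $\cA$ is a filling system of $N$ arcs, and $k$ is an integer
with $25\leq k<g$. Note that $N\geq2g$.

A \emph{state} is a triple $(F,\cB,\cR)$ of the following kind. The
subsurface $F\subset S$ is connected with one boundary component, and
each arc of $\cA$ meets it in at most one arc. We keep the name of an
arc for its intersection with $F$. The set $\cB\subset\cA$ is a basis of
$F$, and the \emph{reserve} $\cR\subset\cB$ consists of arcs which are
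pairwise unlinked on $\partial F$. By Lemma~\ref{lem:rank}(1) and the
equality $|\cB|=2\genus(F)$,
\begin{equation}\label{eq:free}
 \genus(F)\leq|\cB\setminus\cR| .
\end{equation}

\begin{lemma}\label{lem:round}
Let $(F,\cB,\cR)$ be a state with $\genus(F)\geq1$. Then there is a
state $(F',\cB',\cR')$, with $F'$ in the interior of $F$, such that
\begin{equation}\label{eq:decay}
 |\cB'\setminus\cR'|\leq\Bigl(1-\frac1{18k}\Bigr)|\cB\setminus\cR| .
\end{equation}
Moreover, the interior of $F\setminus F'$ contains at most $18k$
disjoint connected subsurfaces, each of positive genus and with one
boundary component transverse to $\cA$, such that:
\begin{enumerate}
\item each has genus at most $5g/k$;
\item their total genus is at least $\genus(F)-\genus(F')-18k$;
\item each meets $\cA$ in at most $12N/k$ arcs;
\item each arc of $\cA$ meets their union in at most two arcs.
\end{enumerate}
\end{lemma}

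\begin{proof}
Cut $\partial F$ into at most $k$ intervals, each containing at most
$\lceil2N/k\rceil\leq3N/k$ endpoints of $\cA$. Also cut it into at most
$k$ intervals, each containing at most $\lceil4g/k\rceil\leq5g/k$
endpoints of $\cB$. Apply Lemma~\ref{lem:clusters} to the common
refinement and to $\cR$. After adding an empty cluster if necessary, the
number of clusters is even and at most $18k$.

Choose a perfect matching of the clusters uniformly at random, and call
the union of two matched clusters a \emph{group}. A group consists of at
most four intervals. Let $\cD$ be the set of arcs of $\cB$ with both
ends in the same group. Then $\cR\subset\cD$ for every matching, and
every other arc of $\cB$ belongs to $\cD$ with probability at least
$1/(18k)$. Fix a matching for which
\[
 |\cB\setminus\cD|\leq\Bigl(1-\frac1{18k}\Bigr)|\cB\setminus\cR| .
\]
Let $\cC\subset\cD$ and $F'$ be given by Lemma~\ref{lem:rank}(2), and
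put
\[
 \cB'=\cB\setminus\cC,\qquad \cR'=\cD\setminus\cC .
\]
This is a state. Since $\cB'\setminus\cR'=\cB\setminus\cD$, inequality
\eqref{eq:decay} holds.

To construct the subsurfaces, push $\partial F$ slightly into $F$. The
resulting circle crosses each arc once near each of its endpoints.
Attach to this circle a parallel copy, disjoint from $\cA$, of each arc
of $\cC$. We obtain a graph in $F\setminus F'$ of genus
\[
 |\cC|/2=\genus(F)-\genus(F').
\]
Delete a short segment of the circle at each cut point, and call the
remaining graph $H$. It has at most $18k$ components, and its genus is
at least $|\cC|/2-18k$. Because $\cC\subset\cD$, each component of $H$
uses intervals from a single group.

By (G1), each component of $H$ of positive genus contains a connected
subgraph with one face and the same genus. Thin regular neighborhoods of
these subgraphs are the required subsurfaces, and (2) holds. A group
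contains at most $20g/k$ endpoints of $\cB$, so a component of $H$
contains at most $10g/k$ copies of arcs of $\cC$. Its first Betti number
is at most $10g/k$, which gives (1). The graph $H$ crosses $\cA$ only
near the endpoints of arcs on $\partial F$. A group contains at most
$12N/k$ such endpoints, and each arc has two. This gives (3) and (4).
\end{proof}

\subsection{The splitting}
Put $\nu=\lceil18k\log(2k)\rceil$.

\begin{proposition}\label{prop:split}
The interior of $S$ contains disjoint connected subsurfaces
$S_1,\ldots,S_r$, with $r\leq18k\nu+1$, each of positive genus and with
one boundary component transverse to $\cA$, such that
\begin{equation}\label{eq:split-genus}
 \genus(S_j)\leq\frac{5g}k,\qquad
 \sum_j\genus(S_j)\geq g-18k\nu .
\end{equation}
If $n_j(a)$ is the number of components of $a\cap S_j$ and
$N_j=\sum_an_j(a)$, then every $a\in\cA$ satisfies
\begin{equation}\label{eq:split-load}
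 \sum_jn_j(a)\leq2\nu+1,\qquad
 \sum_jn_j(a)N_j\leq C_1N\log k,
\end{equation}
where $C_1\geq1$ is universal.
\end{proposition}

\begin{proof}
Start with $F=S$, a basis contained in $\cA$, and the empty reserve.
Apply Lemma~\ref{lem:round} $\nu$ times, stopping early if the genus
becomes zero. By \eqref{eq:free} and \eqref{eq:decay}, the last surface
$F$ has genus at most
\[
 2g\,e^{-\nu/(18k)}\leq g/k .
\]
Let the $S_j$ be all the subsurfaces produced by the lemma, together
with the last surface $F$ if its genus is positive. The bound on $r$ and
\eqref{eq:split-genus} follow.

Each round contributes at most $2$ to the first sum in
\eqref{eq:split-load}, and at most $24N/k$ to the second. The last
surface contributes at most $1$ and $N$, respectively. The second sum is
therefore at most $24\nu N/k+N$.
\end{proof}

\section{Tree decompositions of small load}\label{sec:trees}

\subsection{Surfaces of small complexity}
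The part of $S$ outside the $S_j$ has complexity polynomial in $k$.
There we can afford to remove handles one at a time, as in the
construction of canonical systems of loops in \cite{LPVV}.

\begin{lemma}\label{lem:crude}
Let $Y$ be a compact connected surface with nonempty boundary and
$\chi(Y)<0$, carrying a filling arc system. Then $Y$ has a tree
decomposition in which each curve meets each arc at most four times.
\end{lemma}

\begin{proof}
Let $G$ be the dual graph. A face of a subgraph of $G$ meets each arc at
most twice. Using (G1), merge the faces of $G$ one at a time into a
fixed face. The successive merged faces are disjoint separating curves.
Each of them bounds a pair of pants together with the previous one and a
component of $\partial Y$. We arrive at a subgraph with one face and the
same genus as $Y$.

Suppose that this subgraph has positive genus. Delete an edge $e_1$ by
(G2) and then an edge $e_2$ by (G1). The new subgraph has one face
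$\gamma$, and its genus is smaller by one. The region between $\gamma$
and the previous face is a torus with two holes. It is a regular
neighborhood of $\gamma\cup e_1\cup e_2$, where the ends of $e_1$ and
$e_2$ alternate on $\gamma$.

Let $\Gamma$ be the union of $e_1$, $e_2$, and a segment of $\gamma$
containing their four ends. This graph meets each arc at most twice, and
its regular neighborhood is a one-holed torus. We take the boundary of
this torus, a nonseparating cycle of $\Gamma$, and $\gamma$. They cut
the region into two pairs of pants, and each meets every arc at most
four times. Repeat until the genus is zero, and discard trivial and
repeated curves.
\end{proof}

\subsection{The recursion}

\begin{proposition}\label{prop:tree}
Let $S$ have genus $g\geq3$ and one boundary component, and let $\cA$ be
a filling system of $N$ arcs. Then $S$ has a tree decomposition of depth
at most $e^{C\vartheta(g)}$ and load at most $e^{C\vartheta(g)}N$.
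\end{proposition}

\begin{proof}
Fix an integer $k\geq25$. We show by induction on $t\geq0$ that, if
$1\leq g\leq k(k/5)^t$, there is a tree decomposition with
\begin{equation}\label{eq:induction}
 \text{depth}\leq C_2(t+1)k^3,\qquad
 \load\leq\Lambda_tN,\qquad
 \Lambda_t=C_2k^5(2C_1\log k)^t,
\end{equation}
where $C_2$ is a sufficiently large universal constant.

If $g\leq k$, apply Lemma~\ref{lem:crude}. There are at most $3k$
curves, so the load is at most $48kN$ and the depth is at most $2k$.

Now let $k<g\leq k(k/5)^t$. Take the subsurfaces $S_j$ of
Proposition~\ref{prop:split}, and let $Y$ be the closure of their
complement. It is connected. By \eqref{eq:split-genus}, it has positive
genus or at least three boundary components, and
\[
 0<-\chi(Y)\leq36k\nu+r\leq Ck^2\log k .
\]
By Lemma~\ref{lem:fill}, the pieces of $\cA$ fill $Y$ and each $S_j$.
Decompose $Y$ by Lemma~\ref{lem:crude}, and decompose each $S_j$ by the
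inductive hypothesis for $t-1$. The union is a tree decomposition $\cP$
of $S$. Its depth is at most $-\chi(Y)+C_2tk^3$, as required.

Fix $a\in\cA$. By \eqref{eq:split-load}, every arc has at most $2\nu+2$
pieces in $Y$. So each of the at most $Ck^2\log k$ curves in the
interior of $Y$ meets each arc at most $4(2\nu+2)$ times. These curves,
together with $\partial S$, contribute at most
\[
 Ck^2\log k\cdot(8\nu+8)^2N\leq C_2k^5N
\]
to the sum in \eqref{eq:load}.

For a curve $\alpha$ in the decomposition of $S_j$, including
$\partial S_j$, the number $i(a,\alpha)$ is at most the sum of the
intersection numbers in $S_j$ of the $n_j(a)$ pieces of $a$ with
$\alpha$. Likewise $|\alpha|$ is at most the corresponding quantity
computed in $S_j$. These curves therefore contribute at most
$n_j(a)\Lambda_{t-1}N_j$. Using \eqref{eq:split-load} again,
\[
 \load(\cP)\leq\bigl(C_2k^5+C_1\Lambda_{t-1}\log k\bigr)N
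 \leq\Lambda_tN .
\]
This proves \eqref{eq:induction}.

Finally, take $k=\max\{25,\lceil e^{\vartheta(g)}\rceil\}$. Since
$k/5\geq\sqrt k$, we may take $t\leq1+2\log g/\vartheta(g)$. Then
\[
 \log\Lambda_t\leq C\vartheta(g)
 +C\,\frac{\log g}{\vartheta(g)}\log\log g\leq C\vartheta(g).
\]
The depth is also at most $e^{C\vartheta(g)}$.
\end{proof}

\section{Passing to the balanced decomposition}\label{sec:balance}

\subsection{A normal form}
A \emph{model} for a pants decomposition $\cP$ of $S$ is a hyperbolic
surface with geodesic boundary, together with a geodesic pants
decomposition of the same topological type in which every curve has
length one. Its pairs of pants are all isometric. A \emph{short segment}
is a geodesic segment of length at most $C$ in one pair of pants. Two
short segments in general position cross at most a universal number of
times, and they cross only if they lie in the same pair of pants.

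For a pair of pants $P$ of $\cP$ and an arc $a$, put
\[
 m_{Pa}=\sum_{\alpha\subset\partial P}i(a,\alpha),
\]
where the three boundary curves are counted with multiplicity. Each
curve occurs at most twice among all the pairs of pants. Thus, with $M$
as in \eqref{eq:schur},
\begin{equation}\label{eq:m}
 \norm m^2\leq6\norm M^2 .
\end{equation}

\begin{lemma}\label{lem:normal}
Let $S^*$ be a model for $\cP$, and let $\cA$ be an arc system on $S$.
There is an orientation-preserving homeomorphism $\phi:S\to S^*$,
matching the decompositions, such that each $\phi(a)$ is homotopic to a
concatenation of short segments of which at most $m_{Pa}$ lie in
$\phi(P)$.
\end{lemma}

\begin{proof}
Put $\cA$ in minimal position with $\cP$, and identify $S$ with $S^*$ by
any orientation-preserving homeomorphism matching the decompositions.
Remove a thin annulus around each interior curve of $\cP$. In each of
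the remaining pairs of pants, the pieces of $\cA$ are disjoint simple
arcs. There are only six isotopy classes of essential arcs in a pair of
pants, and inessential arcs can be pushed close to the boundary. So an
isotopy of the pair of pants, which may move its boundary along itself,
makes the lengths of all pieces at most $C$. Extend these isotopies over
the annuli.

The pieces of $\cA$ in an annulus are disjoint and run from one side to
the other. Their winding numbers differ by at most one. After composing
with a power of the Dehn twist in each annulus, we may assume that they
all wind at most twice. Each component of $a\cap P$ is now homotopic,
relative to its ends, to a short segment. There are at most $m_{Pa}$
such components.
\end{proof}

\subsection{Rebalancing}
We make the balanced type precise. Start from the interval $[0,g]$, and
divide each interval $[i,j]$ with $j-i\geq2$ at $\lfloor(i+j)/2\rfloor$.
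The intervals obtained form a rooted binary tree with $g$ leaves, which
is the tree of a balanced decomposition. Each integer lies in the
interior of at most $\lceil\log_2g\rceil$ of these intervals.

\begin{proof}[Proof of Theorem~\ref{thm:balanced}]
Let $\cP_1$ be the tree decomposition of Proposition~\ref{prop:tree},
let $d$ be its depth, and let $m$ be its matrix. By \eqref{eq:schur} and
\eqref{eq:m},
\begin{equation}\label{eq:m1}
 d\leq e^{C\vartheta(g)},\qquad
 \norm m^2\leq e^{C\vartheta(g)}N .
\end{equation}

We choose a particular model for $\cP_1$. Glue $g-1$ right-angled
hexagons, each with three alternate sides of length $1/2$, along those
sides in the pattern of the tree. The result is a convex right-angled
polygon $\Pi$. It has $g+1$ sides of length $1/2$, which alternate with
$g+1$ other sides $s_0,\ldots,s_g$. We number them so that the side
belonging to the root lies between $s_g$ and $s_0$. Double $\Pi$ along
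$s_0,\ldots,s_g$, and attach a handle to each boundary curve except the
root. Identify $S$ with this model by Lemma~\ref{lem:normal}.

For $i<j$, let $\delta_{ij}$ be the common perpendicular of $s_i$ and
$s_j$ in $\Pi$. Its double is a simple closed geodesic surrounding the
handles $i+1,\ldots,j$. Two distinct perpendiculars meet only if their
indices strictly alternate. The separating curves of $\cP_1$ are doubles
of such perpendiculars. Let $\cP$ consist of the doubles of
$\delta_{ij}$, for $[i,j]$ in the bisection tree, together with the
nonseparating curves of $\cP_1$. This is a balanced decomposition.

Put $Q_{\beta P}=1$ if the curve $\beta\in\cP$ meets the pair of pants
$P$ of $\cP_1$, and $Q_{\beta P}=0$ otherwise. A perpendicular passes
through hexagons lying along a path in the tree. So each row of $Q$ has
at most $Cd$ nonzero entries. A perpendicular which meets a hexagon
either equals or crosses one of the three perpendiculars bounding it. If
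$\delta_{ij}$ crosses $\delta_{uv}$, then $u$ or $v$ lies in the
interior of $[i,j]$. So each column of $Q$ has at most $C\log g$ nonzero
entries. It follows that
\[
 \norm Q^2\leq Cd\log g .
\]

A curve $\beta\in\cP$ meets each pair of pants of $\cP_1$ in at most
three short segments. Lemma~\ref{lem:normal} therefore gives
\[
 i(a,\beta)\leq C\sum_PQ_{\beta P}\,m_{Pa}.
\]
All entries are nonnegative, so the intersection matrix of $\cP$ with
$\cA$ has norm at most $C\norm Q\norm m$. Now \eqref{eq:balanced}
follows from \eqref{eq:m1}.
\end{proof}

For each $g\geq3$, fix once and for all a model $S_g^*$ for the balanced
decomposition. Theorem~\ref{thm:balanced}, Lemma~\ref{lem:normal} and
\eqref{eq:m} combine to give the form of the estimate used below.

\begin{proposition}\label{prop:model}
Let $S$ have genus $g\geq3$ and one boundary component, and let $\cA$ be
a filling system of $N$ arcs. There are an orientation-preserving
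homeomorphism $\phi:S\to S_g^*$ and a nonnegative matrix $m$ with
\[
 \norm m^2\leq e^{C\vartheta(g)}N,
\]
such that each $\phi(a)$ is homotopic to a concatenation of short
segments of which at most $m_{Pa}$ lie in the pair of pants $P$ of
$S_g^*$.
\end{proposition}

\section{Joint crossing numbers}\label{sec:negami}

\begin{proof}[Proof of Theorem~\ref{thm:negami}]
Suppose first that both graphs are connected and cut the surface into
discs. For $i=1,2$, remove an open disc which is a regular neighborhood
of a spanning tree of $G_i$. The remaining edges form a filling system
$\cA_i$ of $N_i\leq e_i$ arcs. Proposition~\ref{prop:model} maps both
systems to $S_g^*$, with matrices $m^{(1)}$ and $m^{(2)}$. Let
$\mathbf 1$ denote a vector with all entries one. Counting crossings of
short segments gives
\begin{align*}
 \sum_{a\in\cA_1}\sum_{b\in\cA_2}i\bigl(\phi_1(a),\phi_2(b)\bigr)
 &\leq C\bigl\langle m^{(1)}\mathbf 1,m^{(2)}\mathbf 1\bigr\rangle\\
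 &\leq C\norm{m^{(1)}}\norm{m^{(2)}}\sqrt{N_1N_2}
 \leq e^{C\vartheta(g)}N_1N_2 .
\end{align*}

After isotopies of $\phi_1$ and $\phi_2$, the essential arcs of each
system are parallel copies of geodesic arcs orthogonal to the boundary.
They then realize all these intersection numbers simultaneously. Each
inessential arc can be drawn in a thin collar of the boundary, where it
crosses each arc of the other system at most four times.

Cap off $S_g^*$ with a round disc. Extend $\phi_i$ so that the spanning
tree of $G_i$ goes into a very small disc about a generic point, from
which the $2N_i$ ends of the other edges run straight to the boundary.
This adds at most $4N_1N_2$ crossings. The homeomorphism
$h=\phi_1^{-1}\phi_2$ proves the theorem in this case.

In general, isolated vertices may be ignored, and we may assume that
$e_1,e_2\geq1$. Replace each edge of $G_i$ by
$w_i=\lceil g/e_i\rceil$ parallel copies. The first Betti number of the
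complement of the new graph is at most $2g+e_i$. So adding at most that
many edges produces a connected graph which cuts the surface into discs.
It has at most $4w_ie_i$ edges. By the first case, the two enlarged
graphs can be superimposed with at most
$e^{C\vartheta(g)}w_1w_2e_1e_2$ crossings.

Now retain one copy of each original edge, chosen uniformly at random.
The retained graphs are isotopic to $G_1$ and $G_2$, and each crossing
survives with probability at most $1/(w_1w_2)$. Some choice has at most
$e^{C\vartheta(g)}e_1e_2$ crossings.
\end{proof}

\section{Distance to the balanced surface}\label{sec:center}

Remove from $S_g^*$ the pair of pants adjacent to the boundary, and glue
the two exposed geodesics together. The result is a closed hyperbolic
surface $Z_g$ of genus $g$ and systole one. There is a $C$-Lipschitz map
\[
 \pi:S_g^*\longrightarrow Z_g
\]
which is the identity outside the removed pair of pants, sends that pair
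of pants onto the glued geodesic, and is constant on $\partial S_g^*$.
When $S_g^*$ is capped off, $\pi$ collapses an annulus to its core. So
it is homotopic to an orientation-preserving homeomorphism.

\subsection{Thick surfaces}
We compare extremal length with a sum of squares of intersection
numbers, in the spirit of \cite{Mi}. The constants must not depend on
the genus, so we give the argument in full.

\begin{proposition}\label{prop:thick}
If $g\geq3$ and $X\in\M_g^{\geq1/10}$, then
\[
 K(X,Z_g)\leq e^{C\vartheta(g)}g .
\]
\end{proposition}

\begin{proof}
Take the Voronoi decomposition of a maximal $(1/50)$-separated subset of
$X$. Its cells are embedded convex polygons of diameter at most $1/25$.
There are at most $Cg$ edges, and each ball of radius $1/20$ meets at
most $C$ of them. Let $G$ be the dual graph, and write $a^*$ for the
Voronoi edge dual to an edge $a$ of $G$.

Remove from $X$ an open regular neighborhood of a spanning tree of $G$.
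The other edges of $G$ form a filling system $\cA$ with at most $Cg$
arcs. Let $\phi$ and $m$ be given by Proposition~\ref{prop:model}, so
that
\begin{equation}\label{eq:m-thick}
 \norm m^2\leq e^{C\vartheta(g)}g .
\end{equation}
Extend $\pi\circ\phi$ by a constant over the removed disc. This gives a
map $f:X\to Z_g$ homotopic to an orientation-preserving homeomorphism.

Fix a simple closed curve $\alpha$ on $X$, and let $q$ be its
differential. Let $\gamma_y$, $0<y<H$, be the closed trajectories, where
$H=\Ext_X(\alpha)^{-1/2}$. For almost every $y$, the curve $\gamma_y$
crosses each $a^*$ a finite number $n_a(y)$ of times. It is then
homotopic to an edge path in $G$ which uses $a$ at most $n_a(y)$ times.
Put
\[
 x_a=\frac1H\int_0^Hn_a(y)\,dy\leq\frac1H\int_{a^*}|q|^{1/2}.
\]
By \eqref{eq:mean}, the square of the last integral is at most $C$ times
the mass of $|q|$ on the $(1/20)$-neighborhood of $a^*$. These
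neighborhoods have bounded overlap. Hence
\begin{equation}\label{eq:x}
 \sum_{a\in\cA}x_a^2\leq\frac C{H^2}=C\Ext_X(\alpha).
\end{equation}

Let $q'$ be the differential of $f(\alpha)$ on $Z_g$. For each pair of
pants $P$ of $S_g^*$, let $b_P^2$ be the mass of $|q'|$ on the
$(1/20)$-neighborhood of $\pi(P)$. Again the overlap is bounded, so
$\sum_Pb_P^2\leq C$. By \eqref{eq:mean}, the image of a short segment in
$P$ has $|q'|^{1/2}$-length at most $Cb_P$.

The map $f$ sends the spanning tree to a point. It sends each $a\in\cA$
to a loop at that point, homotopic to a concatenation of images of short
segments. For almost every $y$ we therefore have
\[
 \Ext_{Z_g}(f(\alpha))^{1/2}
 \leq C\sum_{a\in\cA}n_a(y)\sum_Pm_{Pa}b_P .
\]
Averaging over $y$ and using \eqref{eq:x}, we obtain
\[
 \Ext_{Z_g}(f(\alpha))^{1/2}\leq C\langle b,mx\rangle
 \leq C\norm m\Ext_X(\alpha)^{1/2}.
\]
The proposition follows from \eqref{eq:kerckhoff} and
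\eqref{eq:m-thick}.
\end{proof}

\subsection{Shortening long collars}

\begin{lemma}\label{lem:thin}
If $0<\eps\leq1$ and $X\in\M_g^{\geq\eps}$, then there is
$X'\in\M_g^{\geq1/10}$ with $K(X,X')\leq\pi/(2\eps)$.
\end{lemma}

\begin{proof}
The simple closed geodesics of length less than $1/10$ are disjoint. For
such a geodesic, of length $\ell$, use the coordinates
\eqref{eq:cylinder}. Define $0<y_1<y_2<\pi/2$ by
\[
 \sin y_1=\ell,\qquad \sin y_2=2\ell .
\]
The band $y_1\leq y\leq\pi-y_1$ lies in the standard collar. Delete its
middle part $y_2<y<\pi-y_2$, and glue $x+iy_2$ to $x+i(\pi-y_2)$ along a
seam. Doing this for all these geodesics produces a Riemann surface
$X'$. Each shortened band has height $2(y_2-y_1)\geq2\ell$. Compress
each original band affinely onto the shortened one, and use the identity
elsewhere. This map has dilatation at most $\pi/(2\eps)$.

Let $\sigma$ be the conformal metric on $X'$ inherited from $X$. Near a
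seam, in terms of the signed height $t$, its length density is
\[
 \frac1{\sin(y_2-|t|)}
 =\max\Bigl\{\frac1{\sin(y_2-t)},\frac1{\sin(y_2+t)}\Bigr\}.
\]
So at every point $\sigma$ is supported from below by a metric of
curvature $-1$. By the Ahlfors--Schwarz lemma \cite{Ah}, the hyperbolic
metric of $X'$ is at least $\sigma$. It suffices to show that every
essential closed curve has $\sigma$-length at least $1/10$.

Suppose that the curve meets a seam. If it stays in the corresponding
band, it winds around the band and has length at least
$\ell/\sin y_2=1/2$. If it leaves the band, it has length at least
$\int_{y_1}^{y_2}dy/\sin y\geq\log2$.

Otherwise it is an essential curve in $X$ which avoids the deleted
bands. If it is homotopic to a power of one of the short geodesics, then
lifting it to \eqref{eq:cylinder} shows that its length is at least
$1/2$. If not, its geodesic representative in $X$ has length at least
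$1/10$.
\end{proof}

\section{Proof of the diameter theorem}\label{sec:diameter}

We begin with the lower bound. The first part of the argument is the
observation on dividing curves in expander surfaces from \cite{RT}. We
apply it to many disjoint curves simultaneously and measure them by
extremal length.

\begin{proposition}\label{prop:lower}
For all sufficiently large $g$ and all $0<\eps\leq1$, there are
$X,Y\in\M_g^{\geq\eps}$ with
\[
 K(X,Y)\geq c\,g^2/\eps^2 .
\]
\end{proposition}

\begin{proof}
Both surfaces will have pants decompositions with all curves of length
$\eps$, so both lie in $\M_g^{\geq\eps}$. For $X$, choose a
decomposition containing separating curves
$\alpha_1,\ldots,\alpha_{g-1}$, where $\alpha_j$ cuts off genus $j$. For
$Y$, choose the dual graph to be a cubic graph on $2g-2$ vertices in
which every set $U$ of at most $g-1$ vertices has at least $c|U|$
outgoing edges. Such graphs exist for all large $g$ \cite{Bo}.

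Let $\alpha$ be a separating simple closed geodesic on $Y$ with genus at
least $g/3$ on each side. We claim that it crosses at least $cg$ curves
of the decomposition. Let $t$ be the number of pairs of pants whose
interiors meet $\alpha$. The other pairs of pants form two sets
$U_1,U_2$, one on each side of $\alpha$. Comparing areas gives
\[
 |U_i|+t\geq2g/3-1 .
\]
If $t\leq g/6$, both sets have at least $g/3$ elements. An edge leaving
the smaller set either leads to one of the $t$ pairs of pants or
corresponds to $\alpha$ itself. Thus $3t+1\geq cg/3$. In either case
$t\geq cg$ for large $g$, after decreasing $c$. Each of these $t$ pairs
of pants has a boundary curve crossed by $\alpha$, and the claim
follows.

Give each standard collar of the decomposition of $Y$ its flat conformal
metric of circumference one, and let the metric vanish elsewhere. Each
collar has the same height $H\geq2/\eps$, and the total area is
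$(3g-3)H$. By the claim, every closed curve homotopic to such an
$\alpha$ has length at least $cgH$.

Let $f:X\to Y$ be $K$-quasiconformal. For $g/3\leq j\leq2g/3$, let $A_j$
be the image of the standard collar of $\alpha_j$. These are at least
$g/4$ disjoint annuli, each of modulus at least $2/(K\eps)$. The
length--area inequality in the metric just defined gives
\[
 \frac g4\cdot\frac2{K\eps}
 \leq\sum_j\modu(A_j)
 \leq\sum_j\frac{\Area(A_j)}{(cgH)^2}
 \leq\frac{3gH}{(cgH)^2}
 \leq\frac{C\eps}g .
\]
Hence $K\geq cg^2/\eps^2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The surface $Z_g$ lies in $\M_g^{\geq\eps}$ for every $\eps\leq1$. By
Lemma~\ref{lem:thin} and Proposition~\ref{prop:thick}, every
$X\in\M_g^{\geq\eps}$ satisfies
\begin{equation}\label{eq:center}
 d_T(X,Z_g)\leq\frac12\log\frac g\eps+C\vartheta(g).
\end{equation}
Together with Proposition~\ref{prop:lower} and the triangle inequality,
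this gives
\[
 \log\frac g\eps-C\leq\diam_T(\M_g^{\geq\eps})
 \leq2\rad_T(\M_g^{\geq\eps})
 \leq\log\frac g\eps+C\vartheta(g),
\]
which contains all four assertions.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:wp}]
Only the last inequality remains to be proved. We first move an
arbitrary surface into the thick part. Put
$\lambda_\alpha=\nabla\ell_\alpha^{1/2}$, where $\nabla$ is the
Weil--Petersson gradient. For disjoint simple closed geodesics of length
at most $1/10$, we have
\[
 \langle\lambda_\alpha,\lambda_\beta\rangle
 \geq\frac{\delta_{\alpha\beta}}{2\pi},\qquad
 \Bigl\|\sum_\alpha u_\alpha\lambda_\alpha\Bigr\|_{\WP}^2
 \leq\sum_\alpha u_\alpha^2
\]
for all real $u_\alpha$. The first inequality follows from Riera's
formula \cite{Ri}, and the second from \cite[Proposition~3.6]{Wu}.

Choose a smooth function $0\leq\psi\leq1$ which equals one on $[0,1/20]$
and vanishes on $[1/10,\infty)$. The vector field
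$V=\sum_\alpha\psi(\ell_\alpha)\lambda_\alpha$ has norm at most
$\sqrt{3g}$. Along its flow, $\ell_\alpha^{1/2}$ increases at rate at
least $1/(2\pi)$ whenever $\ell_\alpha\leq1/20$. So each forward orbit
stays in a compact part of $\M_g$, and it lies in $\M_g^{\geq1/20}$ at
time $2$. Every point of $\M_g$ is thus within Weil--Petersson distance
$2\sqrt{3g}$ of $\M_g^{\geq1/20}$.

A unit tangent vector for $d_T$ is represented by a Beltrami
differential of modulus one, and harmonic projection does not increase
the $L^2$ norm. This gives Linch's inequality
$d_{\WP}\leq\sqrt{4\pi(g-1)}\,d_T$ \cite{Li}. Applying
\eqref{eq:center} with $\eps=1/20$, we conclude that
\[
 \diam_{\WP}(\M_g)\leq4\sqrt{3g}
 +2\sqrt{\pi g}\,\bigl(\log g+C\vartheta(g)\bigr),
\]
and the corollary follows.
\end{proof}

\end{document}
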